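\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts, amssymb, parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\ET}{E_{\mathrm{T}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ls}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
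\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Global Schr\"odinger maps]{Unconditional global regularity of Schr\"odinger maps: energy below $\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $\partial_t\vp=\vp\times\Delta\vp$ for smooth maps from $\R^2$ to $\mathbf S^2$. We prove that every solution with energy less than $\pi$ is global, obeys uniform Sobolev bounds, and scatters. No symmetry, energy dispersion, or a priori spacetime bound is assumed. At arbitrary energy, the same conclusions hold if the free evolution of the data has small amplitude and its wave packets are lighter than the Townes soliton. The main new tool is an interaction Morawetz inequality for the energy density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the Cauchy problem for Schr\"odinger maps,
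\begin{equation}\label{SM}
\partial_t\vp=\vp\times\Delta\vp,\qquad \vp(0)=\vp_0:\R^2\to\mathbf S^2\subset\R^3 .
\end{equation}
Smooth solutions tending to a point $Q$ at infinity conserve $\|\vp-Q\|_{L^2}$ and the scale-invariant energy $E(\vp)=\frac12\int|\nabla\vp|^2dx$. The least energy of a nonconstant harmonic map is $4\pi$. The threshold conjecture predicts global regularity below this level, and blowup does occur just above it \cite{MRR}.

Bejenaru, Ionescu, Kenig, and Tataru \cite{BIKT} proved global regularity for sufficiently small energy. Large solutions have been treated under radial symmetry \cite{GK} and equivariance \cite{BIKT2}. Without symmetry, Smith \cite{Sm} proved global regularity below $4\pi$ under two assumptions: the data are small in $\dot B^1_{2,\infty}$, and the solution obeys an a priori $L^4$ bound. He removed the second assumption in \cite{Sm2}. Dodson and Smith \cite{DS} removed the first while keeping the second; see also \cite{CH}. Other results with Besov smallness are in \cite{Do2, DM}. In the opposite direction, Wei \cite{We} and Chung and Han \cite{CH2} constructed small-amplitude traveling waves, seen numerically in \cite{Co}. These do not scatter, and their energies tend to
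\[
\ET:=\|R_0\|_{L^2}^2\approx11.70<4\pi ,
\]
where the Townes soliton $R_0$ is the positive radial $H^1$ solution of $\Delta R_0-R_0+R_0^3=0$.

Our purpose is to remove both assumptions of \cite{Sm} at once, on an explicit range of energies.

\subsection{Preliminaries}

Let $H_Q^\infty$ be the set of maps $\vp:\R^2\to\mathbf S^2$ with $\vp-Q\in H^\sigma$ for every $\sigma$. Such data launch a unique solution in $C([-T,T];H^\infty_Q)$, with $T$ depending only on $\|\vp_0-Q\|_{H^{25}}$; see \cite{Mc} and \cite[Theorem 1.1]{Sm}.

The multiplier $P_{\le k}$ has a radial symbol with values in $[0,1]$, equal to $1$ for $|\xi|\le\frac54 2^k$ and to $0$ for $|\xi|\ge\frac85 2^k$. We arrange that the symbol of $P_k=P_{\le k}-P_{\le k-1}$ has a smooth square root. We put $P_{[a,b]}=\sum_{a\le k\le b}P_k$ and $\tP_k=P_{[k-1,k+1]}$, write $\PP$ for the Leray projection, and set
\[
K_s(x):=s^{-2}\jb{x/s}^{-10},\qquad \|g\|_*:=\sup_k2^{-k}\|P_kg\|_{L^\infty}.
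\]
If a weight satisfies $m(x+z)\ls\jb{z/s}^Cm(x)$, then convolution with a Schwartz kernel of scale $\ls s$ is bounded on $L^p(m\,dx)$. We call this and its consequences the weighted Bernstein inequality.

\subsection{Global theory}

We say that the solution of \eqref{SM} \emph{scatters} if it belongs to $C(\R;H_Q^\infty)$, satisfies
\begin{equation}\label{bounds}
\|\nabla\vp\|_{L^4(\R\times\R^2)}\ls1,\qquad
\sup_t\|\nabla^\sigma\vp(t)\|_{L^2}\ls_\sigma\|\nabla^\sigma\vp_0\|_{L^2}\quad(\sigma=1,2,\dots),
\end{equation}
and its derivative field $\psi$ in the Coulomb gauge (see \S\ref{S:gauge}) is such that $e^{-it\Delta}\psi(t)$ converges in $L^2$ as $t\to\pm\infty$. Here is our main result.

\begin{thm}\label{T:main}
Let $E<\pi$. For every $\vp_0\in H_Q^\infty$ with $E(\vp_0)\le E$, the solution of \eqref{SM} scatters. The constants in \eqref{bounds} depend only on $E$ and $\sigma$.
\end{thm}

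The proof also weakens the hypotheses of \cite{Sm, Sm2} at all higher energies. Put
\[
\Psi_0:=\tfrac12(1-i\vp_0\times)(\partial_1\vp_0+i\partial_2\vp_0),\qquad
\mathcal W_\eps(\vp_0):=\sup\|1_B(x)1_{B'}(-i\nabla)e^{it\Delta}\Psi_0\|_{L^2}^2 ,
\]
where the supremum runs over $t\in\R$ and over discs with $|B||B'|\le1/\eps$. For maps of degree zero, $\|\Psi_0\|_{L^2}^2=E(\vp_0)$. Thus $\mathcal W_\eps$ is the largest amount of energy in one wave packet.

\begin{thm}\label{T:disp}
Given $E<\infty$ and $0<E_0<\ET$, there is $\eps>0$ with the following property. If $\vp_0\in H^\infty_Q$ satisfies $E(\vp_0)\le E$, $\mathcal W_\eps(\vp_0)\le E_0$, and
\begin{equation}\label{lindisp}
\sup_{t\in\R}\|e^{it\Delta}\nabla\vp_0\|_*\le\eps ,
\end{equation}
then the solution scatters, with constants depending only on $E,E_0,\sigma$. The hypotheses hold, in particular, if $E(\vp_0)\le E$ and one of $\sup_k\|P_k\nabla\vp_0\|_{L^2}$, $\|e^{it\Delta}\nabla\vp_0\|_{L^4_{t,x}}$ is small enough in terms of $E$.
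\end{thm}

The constant $\ET$ here cannot be increased. In stereographic coordinates, the traveling waves of \cite[Theorem 1.1, Proposition 3.3]{We} have data $2^{-1/2}\delta e^{ix_1}R_\delta(\delta x)$, with $R_\delta\to R_0$ in $H^3$ as $\delta\to0$. The Fourier transform of $\vp_0-Q$ is then $O(\delta)$ in $L^1$, so \eqref{lindisp} holds for small $\delta$.

We do not claim that $\pi$ is optimal. Theorem \ref{T:main} and \cite{We} place the scattering threshold in $[\pi,\ET]$. Global regularity for general data with energy in $[\pi,4\pi)$ is not settled here.

The proof of Theorem \ref{T:main} has three parts, which are assembled in \S\ref{S:main}.

\textbf{A monotone quantity.}
The energy current of a Schr\"odinger map is not conserved, and this obstructs the usual Morawetz argument; see \cite{Sm3}. We write the non-conservative force as $-4\Im(\bar H\nabla^\perp H)$, where $H$ is the Hopf differential. The positive terms in the Planchon--Vega identity \cite{PV} (see also \cite{CGT}) control $H$ in $\dot H^{1/2}$. When $E<\pi$, they absorb both this force and the focusing pressure.

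\textbf{Long-time estimates.}
The solutions to be excluded are only known to have finite energy, so the Morawetz inequality must be truncated in frequency, as in \cite{CKSTT}. We bound the errors by a recursion in the frequency, modeled on the long-time Strichartz estimates of Dodson \cite{Do}.

\textbf{Minimal solutions.}
We follow the strategy of Kenig and Merle \cite{KM}. Solutions that are energy-dispersed in the sense of Sterbenz and Tataru \cite{ST} are compared with the focusing cubic Schr\"odinger equation and controlled by \cite{Do}. All other large solutions contain bubbles, and weak limits of these produce a minimal solution. As in \cite{Sm, DS}, the nonperturbative magnetic term is handled in physical space.

\section{Gauge field equations}\label{S:gauge}

Norms in this section are taken in $x$.

\subsection{Derivative equations}

Let $\vp:\R^2\to\mathbf S^2$ have finite energy. We call $\psi=(\psi_1,\psi_2)\in L^2$ a \emph{derivative field} of $\vp$ if there are an orthonormal frame $v,w$ with $v\times w=\vp$ and a real divergence-free $A\in L^2$ such that, with $e=v+iw$,
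\begin{equation}\label{frame}
\nabla\vp=\Re(\bar e\psi),\qquad\nabla e=-\psi\vp-iAe .
\end{equation}
Then $\psi=e\cdot\nabla\vp$, $A=w\cdot\nabla v$, and $|\psi|=|\nabla\vp|$. With $D_m=\partial_m+iA_m$, taking curls gives
\begin{equation}\label{curl}
D_1\psi_2=D_2\psi_1,\qquad\curl A=q:=\Im(\psi_1\bar\psi_2)=-\det(\vp,\partial_1\vp,\partial_2\vp).
\end{equation}
Hence $\psi$ determines $A$, and $\int q=0$ because $A\in L^2$.

As in \cite{BIKT2}, put $\psi_\pm=\frac12(\psi_1\pm i\psi_2)$. Let $T_{lm}=\Re(\psi_l\bar\psi_m)-\frac12\delta_{lm}|\psi|^2$. The differentiated equations of \cite[\S2.1]{Sm} read, in the Coulomb gauge,
\begin{equation}\label{sys}
\begin{gathered}
\cL\psi_\pm:=(i\partial_t+\Delta+2iA\cdot\nabla)\psi_\pm=(A_t+|A|^2\mp q)\psi_\pm,\\
A_t=-\Delta^{-1}\partial_l\partial_mT_{lm},\qquad\partial_tA_m-\partial_mA_t=\partial_lT_{lm}.
\end{gathered}
\end{equation}
We abbreviate the first line to $\cL\psi=V\psi$; the matrix $V$ is Hermitian. We also set $f:=\sqrt2\,\psi_+$, so that $|f|^2=\frac12|\psi|^2+q$ and $\|f\|_2^2=E(\vp)$.

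\begin{lem}\label{L:fixed}
Let $(\vp^n,e^n,\psi^n,A^n)$ be as in \eqref{frame}, with $\psi^n,A^n$ bounded in $L^2$. A subsequence converges to another such quadruple, the first two entries in $L^2_{\rm loc}$ and the last two weakly. In the limit, $\psi=0$ if and only if $\vp$ is constant, and then $e$ is constant. Consequently $\|\psi^n\|_*\to0$ if and only if $\|\nabla\vp^n\|_*\to0$, and then $\|e^n\|_{BMO}\to0$.
\end{lem}

\begin{proof}
Use Rellich's theorem, and note that $\psi=0$ forces $A=0$ by \eqref{curl}. For the last assertion, apply this to arbitrary translates and dilates.
\end{proof}

\subsection{The magnetic potential}

Let $G_s=e^{s^2\Delta}$. Throughout the paper we assume
\begin{equation}\label{standing}
E(\vp)\le E,\qquad|G_s\vp|\ge c>0\quad\text{for all }s>0,
\end{equation}
and implicit constants may depend on $E$ and $c$. The quantity $1-|G_s\vp|^2$ is a Gaussian variance of $\vp$. By the Gaussian Poincar\'e inequality it is at most $2s^2G_s|\nabla\vp|^2\le E/\pi$, so \eqref{standing} holds when $E<\pi$. Splitting $\vp$ at frequency $M/s$ bounds the square root of the variance by $C(M\|\nabla\vp\|_*+M^{-1}E^{1/2})$. So \eqref{standing} also holds, with $c=\frac12$, when $\|\nabla\vp\|_*$ is small in terms of $E$.

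We use the homotopy $U/|U|$, where $U=G_s\vp$, in place of the heat flow behind the caloric gauge. Put
\[
\Gamma_s:=|U|^{-3}\det(U,\partial_sU,\nabla U).
\]
For $m\le2$ we have $s^m|\nabla^m\Gamma_s|\ls\sum_\kappa|\kappa_s*\nabla\vp|^2$. The sum is over finitely many Schwartz kernels, and $\kappa_s=s^{-2}\kappa(\cdot/s)$. The embedding $\dot H^{1/2}\subset L^4$ and Plancherel give $\int_0^\infty\|\Gamma_s\|_2ds\ls1$. Since the pullback of the area form by $U/|U|$ is closed, $\curl\int_0^\infty\Gamma_sds=q$. Hence the divergence-free field with curl $q$ is
\begin{equation}\label{Arep}
A=\PP\int_0^\infty\Gamma_s\,ds,\qquad\|A\|_2\ls1 .
\end{equation}
As $\|A\|_4^2\ls\|A\|_2\|\nabla A\|_2$, it follows that
\begin{equation}\label{VL2}
\|V\|_2+\|\nabla A\|_2+\|A\|_4^2\ls\|\psi\|_4^2 .
\end{equation}

An $H_Q^\infty$ solution obeying \eqref{standing} admits this gauge. Indeed, $q$ and $T$ do not depend on the frame, so \eqref{Arep} and \eqref{sys} define a smooth connection $(A_t,A)$. Its curvature is that of $\vp^*T\mathbf S^2$: the mixed components of the two curvatures decay and have the same curl and divergence. It therefore differs from the connection of any smooth frame by an exact form, which we remove by rotating the frame. All derivatives of the new frame are bounded locally in time, so $\psi\in C^1_tH^\infty_x$.

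For $p\in\{\frac32,2\}$ define
\[
W_p^{(j)}:=2^j\jb{2^jx}^{-p}*|P_j\psi|^2,\qquad\gamma(r):=\min(r^{-1/8},r^{-15/8}).
\]

\begin{lem}\label{L:A}
For measurable $\Sigma\subset(0,\infty)$ we can write $\PP\int_\Sigma\Gamma_sds=\sum_jA^{(j)}_\Sigma$, where the $A^{(j)}_\Sigma$ are real and divergence-free, and
\begin{gather}
|A_\Sigma^{(j)}|\ls W_2^{(j)},\qquad\|A_\Sigma^{(j)}\|_2\ls\|P_j\psi\|_4^2\int_\Sigma\gamma(2^js)\,ds\ls2^{-j}\|P_j\psi\|_4^2,\label{Aj}\\
\iint\frac{|A_\Sigma^{(j)}(x)-A_\Sigma^{(j)}(x')|}{|x-x'|^2}g(x)g(x')\,dx\,dx'\ls\int W^{(j)}_{3/2}\,g^2dx\qquad(g\ge0).\label{Adiff}
\end{gather}
We omit $\Sigma$ when it is $(0,\infty)$.
\end{lem}

\begin{proof}
Let $\sigma=\max(s,2^{-j})$. We claim that
\[
|\kappa_s*(\bar eP_j\psi)|\ls\min(1,(2^js)^{-1})\,(K_\sigma*|P_j\psi|^2)^{1/2}.
\]
For $s\le2^{-j}$ this follows from $|P_j\psi|^2\ls K_{2^{-j}}*|P_j\psi|^2$. Otherwise write $P_j\psi=\dv\nabla\Delta^{-1}P_j\psi$, integrate by parts, and use Cauchy--Schwarz with $\|\nabla e\|_2\ls1$.

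By \eqref{frame} and Cauchy--Schwarz in $j$, we get $s^m|\nabla^m\Gamma_s|\ls\sum_jF_{s,j}$, where $F_{s,j}=\gamma(2^js)K_\sigma*|P_j\psi|^2$. Also $s^m|\nabla^mF_{s,j}|\ls F_{s,j}$. Hence $\Gamma_{s,j}:=\Gamma_sF_{s,j}/\sum_iF_{s,i}$ satisfies $s^m|\nabla^m\Gamma_{s,j}|\ls F_{s,j}$ for $m\le2$. Set $A_\Sigma^{(j)}=\int_\Sigma\PP\Gamma_{s,j}ds$. The $L^2$ bound is immediate.

Using the cancellation of the kernel of $\PP$ at distances less than $s$, we obtain
\[
|\PP\Gamma_{s,j}|+s|\nabla\PP\Gamma_{s,j}|\ls(s+|x|)^{-2}*F_{s,j}\ls2^j\gamma(2^js)\log(2\sigma/s)\,W_2^{(j)}.
\]
Integration in $s$ gives the pointwise bound. It also gives $|A_\Sigma^{(j)}(x)-A_\Sigma^{(j)}(x')|\ls(2^j|x-x'|)^{1/2}W_2^{(j)}(x)$ for $|x-x'|\le2^{-j}$, which handles that region in \eqref{Adiff}. For the rest, rescale to $j=0$ and use
\[
\jb{x-x'}^{-2}g(x)g(x')\le\jb{x-x'}^{-9/4}g(x)^2+\jb{x-x'}^{-7/4}g(x')^2
\]
together with $\jb x^{-7/4}*\jb x^{-2}\ls\jb x^{-3/2}$.
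\end{proof}

\section{Function spaces and basic estimates}

\subsection{Definitions}

From now on $\|\cdot\|_p$ is the norm of $L^p(I\times\R^2)$, unless stated otherwise. Fix $t_0\in I$ and put
\[
\cD F(t)=\int_{t_0}^te^{i(t-t')\Delta}F(t')\,dt',\qquad g^{[\tau]}=e^{i(t-\tau)\Delta}g(\tau),\qquad
\|g\|_S^2=\sum_k\|P_kg\|^2_{L^\infty_tL^2_x\cap L^4}.
\]
The Littlewood--Paley and Strichartz inequalities give $\|g\|_4\ls\|g\|_S$ and $\|\cD F\|_S\ls\|P_kF\|_{\ell^2L^{4/3}}\ls\|F\|_{4/3}$.

\begin{defin}
A field $\psi\in C(I;L^2)$ is \emph{admissible} if it lies in $S$ on compact subintervals, solves \eqref{sys}, and is at each time a derivative field of $\vp(t)$. Here $\vp\in C(I;L^2_{\rm loc})$ is required to obey \eqref{standing} and $\partial_t\vp=\dv(\vp\times\nabla\vp)$.
\end{defin}

Let $c_0$ be small and $k_0$ large, with $2^{-k_0}\le c_0$. Write $P_k=\sum_\nu\Pi_k^\nu$, a finite sum in which $\Pi^\nu_k$ is $P_k$ times a smooth cutoff to a disc of radius $c_02^k$. The symbol $\Pi_k$ stands for $P_k$ or any $\Pi_k^\nu$. Set
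\begin{gather*}
\cL_k=i\partial_t+\Delta+2iP_{\le k-k_0}A\cdot\nabla,\\
d_k(g)=\sum_\nu\Big(\|\Pi_k^\nu g(t_0)\|_{L^2_x}^2+\|\Im(\overline{\Pi_k^\nu g}\cdot\cL_k\Pi_k^\nu g)\|_1\Big).
\end{gather*}
For $v=\Pi_k^\nu g$ we have
\begin{equation}\label{mass}
\partial_t|v|^2+2\dv J_v=2\Im(\bar v\cdot\cL_kv),\qquad J_v=\Im(\bar v\cdot\nabla v)+|v|^2P_{\le k-k_0}A .
\end{equation}
In particular $\|v\|_{L^\infty_tL^2_x}^2\ls d_k(g)$.

\begin{lem}
Let $A\in L^4$ be divergence-free with $\nabla A\in L^2$. Then
\begin{gather}
\|[\Pi_k,A\cdot\nabla]g\|_{\ell^2L^{4/3}}+\|P_{>k-k_0}A\cdot\nabla\Pi_kg\|_{\ell^2L^{4/3}}\ls\|\nabla A\|_2\|P_kg\|_{\ell^2L^4},\label{comm}\\
\lim_{K\to\infty}\|[P_{[-K,K]},A\cdot\nabla]g\|_{4/3}=0\qquad(g\in L^4).\label{DL}
\end{gather}
\end{lem}

\begin{proof}
The field $P_{\le k}A$ contributes at most $C\|\nabla A\|_2\sum_{j\le k+3}2^{j-k}\|P_jg\|_4$ to the commutator. Since $A\cdot\nabla g=\dv(Ag)$, the other terms in \eqref{comm} are $O(2^k\|P_{>k-k_0}A\|_2\|g\|_4)$. Both bounds are square summable.

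The limit \eqref{DL} is the commutator lemma of \cite{DL}. If $\kappa$ is the kernel of $P_{\le k}$, then $[P_{\le k},A\cdot\nabla]$ has kernel $\nabla\kappa(x-x')\cdot(A(x')-A(x))$. So it is bounded from $L^4$ to $L^{4/3}$, uniformly in $k$. The limit is clear for Schwartz $g$ whose spatial spectrum is compact and avoids $0$, and such $g$ are dense.
\end{proof}

Differentiating $\|P_{[-K,K]}\psi\|^2_{L^2_x}$ and using \eqref{DL} shows that admissible fields conserve energy. The equation and Bernstein's inequality also give
\begin{equation}\label{holder}
\|P_k\psi(t)-P_k\psi(t')\|_{L^\infty_x}\ls_L2^k(2^{2k}|t-t'|)^{1/4}\qquad\text{if }\|\psi\|_4\le L .
\end{equation}

\subsection{Local smoothing}

\begin{defin}
A weight $W\ge0$ on $I\times\R^2$ is \emph{$l$-tame with bound $\cM$} if for each unit vector $\theta$ there are functions $a,w$ with $|a|\ls\cM$, $\nabla a=w\theta$, $W\ls w$, and
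\[
w(t,x+z)\le C_0\jb{2^lz}^2w(t,x),\qquad|\partial_ta|\le C_02^lw+\beta(t),\qquad\|\beta\|_{L^1(I)}\ls\cM .
\]
Here $C_0=C_0(E,c)$ is large enough for \eqref{Wk} and Lemma \ref{L:tame} below. It does not depend on $c_0$ or $k_0$.
\end{defin}

\begin{lem}\label{L:kato}
If $W$ is $(k-k_0)$-tame with bound $\cM$, then
\[
2^k\iint W|P_kg|^2\ls\cM\,d_k(g),\qquad\|\cD\tP_k(W^{1/2}F)\|_{L^\infty_tL^2_x\cap L^4}\ls(2^{-k}\cM)^{1/2}\|F\|_2 .
\]
\end{lem}

\begin{proof}
Let $v=\Pi_k^\nu g$, let $\xi_0$ be the center of the corresponding disc, and take $\theta=\xi_0/|\xi_0|$. By \eqref{Arep}, $|P_{\le k-k_0}A|\ls2^{k-k_0}$. The weighted Bernstein inequality then gives $\int w\,|J_v-\xi_0|v|^2|\,dx\le Cc_02^k\int w|v|^2dx$, with $C$ independent of $c_0,k_0$. For small $c_0$, \eqref{mass} yields
\[
\frac d{dt}\int a|v|^2dx\ge|\xi_0|\int w|v|^2dx-\beta\|v\|_{L^2_x}^2-C\cM\|\Im(\bar v\cdot\cL_kv)\|_{L^1_x}.
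\]
Integration proves the first bound. The same argument shows $2^k\iint W|e^{it\Delta}\tP_ku|^2\ls\cM\|u\|_{L^2}^2$. The second bound follows by duality, Strichartz, and the Christ--Kiselev lemma \cite{CK}.
\end{proof}

For admissible $\psi$ on a compact interval $I$, and $J\subset I$, define
\begin{equation}\label{Wk}
W_k=\sum_{j\le k-k_0}W^{(j)}_{3/2},\qquad\cM=\sum_jd_j(\psi),\qquad\cB_J(g)=\sum_k2^k\int_J\int W_k|P_kg|^2,
\end{equation}
and write $\cB_J=\cB_J(\psi)$. The weight $W_k$ is $(k-k_0)$-tame with bound $\cM$. To see this, let $\Theta$ be a primitive of $\jb r^{-3/2}$ and take $a=\sum_{j\le k-k_0}\sum_\nu\Theta(2^j\theta\cdot x)*|\Pi^\nu_j\psi|^2$. Then use \eqref{mass} and the weighted Bernstein inequality. In particular $\cB_I\ls\cM^2$. By Lemma \ref{L:A},
\begin{equation}\label{split}
A=A_k'+A_k'',\qquad A'_k:=\sum_{j\le k-k_0}A^{(j)},\qquad|A_k'|\ls W_k,\qquad\|A''_k\|_2\ls2^{-k}\|\psi\|_4^2 .
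\end{equation}

\subsection{The controlling norm}

The next result is a version, for admissible fields, of the continuation criterion of \cite{DS}.

\begin{prop}\label{P:control}
Let $\psi$ be admissible on a compact interval $I$, with $\|\psi\|_4\le L$. Then $\|\psi\|_S+\cM+\cB_I\ls_L1$, and
\begin{equation}\label{free}
\|\psi-\psi^{[\tau]}\|^2_{S(J)}\ls_L\|\psi\|_{L^4(J)}^4+\cB_J\qquad(\tau\in J\subset I).
\end{equation}
If $\vp\in C(I;H_Q^\infty)$, then $\sup_I\|\nabla^\sigma\vp\|_{L^2_x}\ls_{L,\sigma}\|\nabla^\sigma\vp(t_0)\|_{L^2_x}$ for every integer $\sigma\ge1$.
\end{prop}

\begin{proof}
Let $\delta=\|\psi\|_4$. For $g\in S$ put $r(g)=\|\cL g\|_{4/3}+\delta^2\|g\|_S$. By \eqref{VL2}, \eqref{comm}, \eqref{split}, and Lemma \ref{L:kato},
\begin{gather*}
\sum_kd_k(g)\ls\|g(t_0)\|_{L^2_x}^2+\|g\|_S\,r(g),\qquad\cB_I(g)\ls\cM\sum_kd_k(g),\\
\|g-g^{[t_0]}\|_S\ls r(g)+(\cM\cB_I(g))^{1/2}.
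\end{gather*}
For $X=\|\psi\|_S$ we have $r(\psi)\ls\delta^2X$, so $X\ls1+\delta^2X+(1+\delta X)^3$. If $\delta$ is small, continuity in the endpoints of $I$ gives $X\ls1$. Subdividing $I$ bounds $X$ in general, and hence $\cM$ and $\cB_I$. The last displayed estimate, applied on $J$, gives \eqref{free}.

Now let $\vp$ be smooth. At fixed time, $\|\nabla^aA\|_{L^4}\ls\|\nabla^aq\|_{L^{4/3}}\ls\|\nabla^a\psi\|_{L^4}$. Hence $\|\nabla^aV\|_{L^2}+\|\nabla^{a+1}A\|_{L^2}\ls\|\psi\|_{L^4}\|\nabla^a\psi\|_{L^4}$. By the Leibniz rule and interpolation, $g=\nabla^m\psi$ satisfies $r(g)\ls_m\delta^2\|g\|_S$. So $\|g\|_S\ls\|g(t_0)\|_{L^2_x}$ for small $\delta$, and we subdivide again.

It remains to see that $\|\nabla^m\psi\|_{L^2}\sim\|\nabla^{m+1}\vp\|_{L^2}$ at fixed time. The Gagliardo--Nirenberg inequality gives
\[
\Big\|\prod_{i=1}^r\nabla^{a_i}Z\Big\|_{L^2}\ls\|Z\|_{L^2}^{r-1}\|\nabla^mZ\|_{L^2}\qquad\text{if }\sum_i(a_i+1)=m+1 .
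\]
Applied to either formula for $q$, it bounds $\|\nabla^mA\|_{L^2}$ by either norm. Now differentiate \eqref{frame} and $\psi=e\cdot\nabla\vp$, and apply it with $Z=(\psi,A)$ and $Z=(\nabla\vp,A)$.
\end{proof}

Thus a smooth solution obeying \eqref{standing} scatters as soon as $\|\psi\|_4$ is bounded on its lifespan. The limits of $e^{-it\Delta}\psi(t)$ exist by \eqref{free}.

Cut $I$ into $m$ intervals $J_i\ni\tau_i$ on which the right side of \eqref{free} is $O_L(1/m)$. Then
\begin{equation}\label{step}
\Big\|\psi-\sum_i1_{J_i}\psi^{[\tau_i]}\Big\|_4\ls_Lm^{-1/4}.
\end{equation}

\begin{cor}\label{C:closed}
Let $\psi^n$ be admissible on a compact interval and bounded in $L^4$. A subsequence converges in $L^2_{\rm loc}$ to an admissible $\psi$, and $\psi^n(t_n)\rightharpoonup\psi(t)$ whenever $t_n\to t$.
\end{cor}

\begin{proof}
Free waves bounded in $L^2_x$ are precompact in $L^2_{\rm loc}$ by local smoothing. Hence so are the $\psi^n$, by \eqref{step}. Weak convergence at each time follows from \eqref{holder}. The maps converge in $C_tL^2_{\rm loc}$ since $\partial_t\vp^n$ is bounded in $\dot H^{-1}$.

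By Lemma \ref{L:fixed}, $\psi(t)$ is a derivative field of $\vp(t)$ and $A^n(t)\rightharpoonup A(t)$. As $\nabla A^n$ is bounded in $L^2$, we get $A^n\to A$ in $L^2_{\rm loc}$. Therefore $V^n\rightharpoonup V$ in $L^2$ and the equations pass to the limit. The $S$ bound is inherited. Together with the equation it gives $\psi\in C_tL^2_x$.
\end{proof}

\section{Proofs of Theorems \ref{T:main} and \ref{T:disp}}\label{S:main}

We state four propositions and deduce the theorems from them. The propositions are proved in \S\S\ref{S:mor}--\ref{S:prof}.

\subsection{Morawetz and long-time estimates}

The error made in truncating at frequency $2^k$ is measured by
\begin{gather*}
\mu_k:=K_{2^{-k}}*\big(|P_{\le k}\psi|^2+|\nabla P_{\le k}A|\big),\\
y_k(t)^2:=\int|P_{>k}\psi|^4+\mu_k\big(|P_{>k}\psi|^2+2^{-2k}|\nabla P_{\le k}\psi|^2\big)dx,\qquad\cY_k(J):=\int_Jy_k^2\,dt .
\end{gather*}
By \eqref{VL2}, $\cY_k(J)\ls\|\psi\|_{L^4(J)}^4$.

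\begin{prop}\label{P:mor}
Let $E<\pi$, and let $\psi$ be admissible on $J=[t_1,t_2]$. Then
\[
\int_J\|P_{\le k}\psi\|_{L^8_x}^4dt\ls\max_{i=1,2}\|\nabla P_{\le k}\psi(t_i)\|_{L^2_x}+2^k\cY_k(J).
\]
\end{prop}

\begin{prop}\label{P:long}
There are an integer $m\ge1$ and $\eta_0>0$ with the following property. If $\psi$ is admissible on a compact interval $J$ and $\sup_J\|P_{>k}\psi\|_{L^2_x}\le\eta_0$, then
\[
\cY_{k+m}(J)\le2^{-3m/2}\cY_k(J)+C\inf_J\|P_{>k}\psi\|_{L^2_x}^2 .
\]
\end{prop}

\subsection{Profiles}

The transformations
\[
(g\Phi)(t_*+t,x_*+x)=\lambda^{-1}e^{i(x\cdot\xi-t|\xi|^2)}\Phi\big(\lambda^{-2}t,\lambda^{-1}(x-2t\xi)\big)
\]
form a group together with the constant phases. They preserve the $L^4$ norm, the mass $\|\cdot\|_{L^2_x}^2$, and the free and cubic Schr\"odinger equations. We pass to subsequences without comment.

Two sequences $g_n,g_n'$ are \emph{equivalent} if $g_n^{-1}g_n'$ converges, and \emph{orthogonal} if it leaves every compact set. In the latter case $\|g_n\Phi\,g_n'\Phi'\|_2\to0$ for $\Phi,\Phi'\in L^4$. Each sequence is equivalent to one that is \emph{unboosted} ($\xi_n=0$) or \emph{boosted} ($\lambda_n|\xi_n|\to\infty$). Unboosted symmetries preserve admissibility.

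Let $u^n$ be free waves of bounded mass. Their \emph{profile} along $g_n$ is the weak limit of $g_n^{-1}u^n$. The masses of profiles along pairwise orthogonal sequences add up to at most $\liminf\|u^n\|_{L^2_x}^2$. The theorem of Merle and Vega \cite{MV} states that for each $\eta>0$ there are finitely many pairwise orthogonal $g_n^\alpha$, with profiles $\chi^\alpha$, such that $\|u^n-\sum_\alpha g_n^\alpha\chi^\alpha\|_4\le\eta$ along a subsequence.

\begin{prop}\label{P:persist}
Let $\psi^n$ be admissible on compact intervals $I_n\ni\tau_n,\tau_n'$ and bounded in $L^4$. Suppose that $g_n$ is unboosted, or that it is boosted and $\|\nabla A^n\|_2\to0$. Then for each sign the profiles of $(\psi^n_\pm)^{[\tau_n]}$ and $(\psi_\pm^n)^{[\tau_n']}$ along $g_n$ have the same mass.
\end{prop}

A sequence of admissible fields on compact intervals $I_n$ is \emph{dispersed} if
\[
\sup_k\ \min(1,2^{2k}|I_n|)\,2^{-k}\|P_k\psi^n\|_\infty\to0 .
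\]
This property passes to subintervals.

\begin{prop}\label{P:nls}
Let $\psi^n$ be dispersed with $\|\psi^n\|_4\le L$, and let $t_0=t_{0,n}\in I_n$. Then $\|\nabla A^n\|_2\to0$, $\limsup\cB_{I_n}\le C$, and
\[
\big\|f^n-(f^n)^{[t_0]}-i\cD(|f^n|^2f^n)\big\|_4\le C\cB_{I_n}^{1/2}+o(1).
\]
The constant $C$ does not depend on $L$.
\end{prop}

\subsection{Dispersed solutions}

We use Dodson's theorem \cite{Do}, in the uniform form given by \cite{TVZ}. If $E_0<\ET$, then every solution of $(i\partial_t+\Delta)u=-|u|^2u$ on $\R^2$ with mass at most $E_0$ is global, and $\|u\|_4\ls_{E_0}\|u(0)\|_{L^2}$.

\begin{lem}\label{L:disp}
Let $\psi^n$ be dispersed on intervals having $0$ as an endpoint. If all profiles of $(f^n)^{[0]}$ have mass at most $E_0<\ET$, then $\|\psi^n\|_4$ is bounded.
\end{lem}

\begin{proof}
We first recall a standard consequence of the profile decomposition \cite{MV, Ke}. There are $\delta_0,L_0>0$, depending on $E,E_0$, with the following property. Let $u^n$ be free waves of mass at most $E$ whose profiles have mass at most $E_0$. If $h^n\in L^4$ and $\|h^n-u^n-i\cD(|h^n|^2h^n)\|_4\le\delta_0$, then $\limsup\|h^n\|_4\le L_0$.

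Indeed, decompose $u^n$ with error $\delta_0$. Let $U^\alpha$ solve the cubic equation and agree with $\chi^\alpha$ at the limit of the rescaled initial times, asymptotically if this limit is infinite. Put $\tilde h^n=\sum g_n^\alpha U^\alpha$. By orthogonality and Dodson's theorem,
\[
\limsup\|\tilde h^n\|_4^4\ls_{E_0}E,\qquad\|\tilde h^n-u^n-i\cD(|\tilde h^n|^2\tilde h^n)\|_4\le\delta_0+o(1).
\]
Split time into boundedly many intervals on which $\tilde h^n$ is small in $L^4$. Strichartz estimates then give $\|h^n-\tilde h^n\|_4\le1$ if $\delta_0$ is small.

Now suppose $\|\psi^n\|_4\to\infty$. Starting at $0$, take $p$ adjacent intervals on each of which $\psi^n$ has $L^4$ norm $2L_0$. Proposition \ref{P:nls}, applied on their union, shows that one of them, $J_n$, has $\cB_{J_n}\le2C/p$ for large $n$. Let $\tau_n\in J_n$. By Proposition \ref{P:persist}, all profiles of $(f^n)^{[\tau_n]}$ have mass at most $E_0$. If $p$ is large, Proposition \ref{P:nls} on $J_n$ and the first paragraph give $\limsup\|f^n\|_{L^4(J_n)}\le L_0$. But $|\psi^n|^2=2|f^n|^2-2q^n$ and $\|q^n\|_{L^2(J_n)}\to0$. So $4L_0^2\le2L_0^2$, which is absurd.
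\end{proof}

\subsection{A minimal solution}

We begin the proof of Theorem \ref{T:main}. Fix $E<\pi$ and $c=(1-E/\pi)^{1/2}$. By Proposition \ref{P:control}, it suffices to bound $\|\psi\|_4$ uniformly over admissible fields. Suppose there is no such bound. Let $E_*$ be the infimum of those $E'\le E$ for which fields of energy at most $E'$ have no uniform bound.

Since $\|f\|^2_{L^2_x}\le E<\ET$, Lemma \ref{L:disp} provides $L_1,\eps_1>0$ with the following property. Whenever $\|\psi\|_{L^4(J)}=L_1$, there are $t_*\in J$, $x_*\in\R^2$, and $N=2^k$ with
\[
N^2|J|\ge\eps_1,\qquad|P_k\psi(t_*,x_*)|\ge\eps_1N .
\]
We call the unboosted symmetry with parameters $t_*,x_*,\lambda=1/N$ a \emph{bubble} of $J$. By \eqref{holder},
\begin{equation}\label{bubble}
|P_k\psi(t,x_*)|\gtrsim N\quad\text{on a subinterval of $J$ of length $\sim N^{-2}$ containing }t_* .
\end{equation}

\begin{lem}\label{L:min}
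Let $\psi^n$ be admissible with energy at most $E_*+o(1)$. Let $J_n^i$, $|i|\le n$, be consecutive intervals with $\|\psi^n\|_{L^4(J_n^i)}=L_1$ and with bubbles $g_n^i$. Along a subsequence, all the $g_n^i$ are equivalent. After rescaling by $g_n^0$, each $J_n^i$ converges to a compact nondegenerate interval. On the union of these intervals the rescaled fields converge in $L^2_x$, locally uniformly in time, to an admissible field of energy $E_*$. Its $L^4$ norm is infinite in both time directions.
\end{lem}

\begin{proof}
By diagonalization, any two of the sequences $g_n^i$ are equivalent or orthogonal. Fix $\tau_n\in J_n^0$. By Proposition \ref{P:persist}, the profile of $(\psi^n)^{[\tau_n]}$ along each $g_n^i$ has mass $\gtrsim\eps_1^2$. So there are finitely many equivalence classes, and one of them is infinite.

Rescale by a member of this class, and let the endpoints of each $J_n^i$ converge in $[-\infty,\infty]$. On the interior of the union of the limiting intervals, Corollary \ref{C:closed} gives an admissible limit $\psi$. By \eqref{bubble} and Bernstein's inequality, $\psi$ has $L^4$ norm $\gtrsim1$ on each limiting interval from the class. So $\|\psi\|_4=\infty$, and the energy of $\psi$ is at least $E_*$.

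No energy is therefore lost in the limit, and the weak convergence in Corollary \ref{C:closed} is strong. By Proposition \ref{P:persist}, the profile of $(\psi^n)^{[\tau_n]}$ along this class carries all the mass. Hence there is no other class. All rescaled bubble times then have finite limits, and the remaining assertions follow.
\end{proof}

Apply the lemma to a sequence with $\|\psi^n\|_4\to\infty$, and call the limit $\psi$. Partition its time interval into consecutive intervals $J^i$, $i\in\mathbf Z$, of $L^4$ norm $L_1$, with bubbles $(t_i,x_i,1/N_i)$. Apply the lemma again, now to $\psi$ itself with the index shifted by an arbitrary sequence. This shows that $|J^i|\sim N_i^{-2}$ and that
\begin{equation}\label{compact}
\{N_i^{-1}\psi(t,x_i+\cdot/N_i):t\in J^i,\ i\in\mathbf Z\}\quad\text{is precompact in }L^2 .
\end{equation}

\subsection{Rigidity}

By \eqref{compact}, the bounded nonincreasing function
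\[
\vartheta(r):=\sup_i\sup_{t\in J^i}\big\|\min\big(1,|\nabla|/(rN_i)\big)\psi(t)\big\|_{L^2_x}
\]
tends to $0$ as $r\to\infty$. Choose $C_1\ge4$ so that $\|P_{>k}\psi\|_{L^2_x}\le\eta_0$ on $J^i$ whenever $2^k\ge C_1N_i$. For $a<b$ put
\[
J=J^a\cup\dots\cup J^b,\qquad\cN=\sum_{i=a}^bN_i,\qquad N^*=\max_{a\le i\le b}N_i,\qquad\vartheta_*=\vartheta\Big(\frac{N^*}{N_a+N_b}\Big).
\]

For each $k$, at most $C_12^{-k}\cN$ of these intervals have $C_1N_i>2^k$. Each of them contributes $O(1)$ to $\cY_{k+m}(J)$. Proposition \ref{P:long} applies on each component of the rest, so
\[
\cY_{k+m}(J)\le2^{-3m/2}\cY_k(J)+C(1+2^{-k}\cN).
\]
Since $\cY_k(J)$ is bounded as $k\to-\infty$, iteration gives $\cY_k(J)\ls1+2^{-k}\cN$.

Let $k_*$ be the least integer with $2^{k_*}\ge C_1N^*$. From $k_*$ on, Proposition \ref{P:long} applies on all of $J$. For $k=k_*+pm$ it gives $\cY_k(J)\ls2^{-3pm/2}\cN/N^*+\vartheta_*^2$. On the other hand, \eqref{bubble} and Bernstein's inequality give $\int_{J^i}\|P_{\le k}\psi\|_{L^8_x}^4dt\gtrsim N_i$. Proposition \ref{P:mor} now yields
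\[
\cN\ls2^{-pm/2}\cN+2^{pm}N^*\vartheta_* .
\]
Fixing $p$ large, we get $\cN\ls N^*\vartheta_*$. As $N^*\le\cN$, this forces $\vartheta_*\gtrsim1$, and hence $N^*\ls N_a+N_b$. Therefore
\begin{equation}\label{convex}
\sum_{i=a}^bN_i\ls N_a+N_b\qquad\text{for all }a<b .
\end{equation}

It follows that $\sum_{i\in\mathbf Z}N_i=\infty$. Suppose that $\sum_{i\ge0}N_i=\infty$; the other case is symmetric. Then \eqref{convex} gives $\sum_{i=0}^bN_i\ls N_b$ for large $b$. So these sums, and $N_b$ itself, grow at least exponentially. Since $|J^i|\sim N_i^{-2}$, the time interval has a finite right endpoint $T$. By \eqref{compact}, $\psi(t)\rightharpoonup0$ as $t\to T$. By Lemma \ref{L:fixed}, $\vp(t_n)$ tends to a constant $Q'\in\mathbf S^2$ in $L^2_{\rm loc}$ for some $t_n\to T$.

Let $\chi_R$ be a smooth cutoff to $|x|\ls R$. Since $|\vp-Q'|^2=2-2\vp\cdot Q'$,
\[
\frac d{dt}\int\chi_R^2|\vp-Q'|^2dx=4\int\chi_R\,\partial_l\chi_R\;Q'\cdot\big((\vp-Q')\times\partial_l\vp\big)dx .
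\]
The right side is $O(R^{-1}\|\chi_R(\vp-Q')\|_{L^2_x})$. Thus $\|\chi_R(\vp(t)-Q')\|_{L^2_x}\ls(T-t)/R$. Letting $R\to\infty$ shows that $\vp$ is constant. This contradiction proves Theorem \ref{T:main}.\qed

\subsection{Proof of Theorem \ref{T:disp}}

Take $c=\frac12$. Consider data with bounded energy and $\|\nabla\vp_0^n\|_*\to0$, and any sequence $g_n$. For Schwartz $u$, the function $(g_ne^{it\Delta}u)(0)$ is $O_u(r_n^{-1}\jb{(x-x_n)/r_n}^{-10})$, where $x_n,r_n$ do not depend on $u$. By Lemma \ref{L:fixed}, $\|e^n(0)\|_{BMO}\to0$. In computing profiles along $g_n$, we may therefore replace $e^n(0)$ by the limit $e_*$ of its averages on the discs $B(x_n,r_n)$, and $|e_*|^2=2$. Since $\psi=e\cdot\nabla\vp$ and $\Psi_0=\bar ef(0)/\sqrt2$, we obtain two facts.
\begin{itemize}
\item[(i)] The profiles of $e^{it\Delta}\Psi^n_0$ and $(f^n)^{[0]}$ have the same mass.
\item[(ii)] If the profile of $e^{it\Delta}\nabla\vp_0^n$ vanishes, so does that of $(\psi^n)^{[0]}$.
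\end{itemize}

There are $\eps_2,L>0$ such that $\|\psi\|_{L^4([0,T])}\le L$ whenever $\mathcal W_{\eps_2}(\vp_0)\le E_0$ and $\|\nabla\vp(t)\|_*\le\eps_2$ on $[0,T]$. Otherwise take counterexamples with $\eps_2=1/n$ and $L=n$. They are dispersed by Lemma \ref{L:fixed}. All profiles of $e^{it\Delta}\Psi_0^n$ have mass at most $E_0$, by weak lower semicontinuity. With (i), this contradicts Lemma \ref{L:disp}.

It remains to show that $\|\nabla\vp(t)\|_*$ never reaches $\eps_2$ if $\eps$ is small. Suppose it first does so at times $T_n$, for data satisfying the hypotheses with $\eps=1/n$. Then $\psi^n$ is bounded in $L^4([0,T_n])$. By Lemma \ref{L:fixed}, $(\psi^n)^{[T_n]}$ has a nonzero profile along an unboosted sequence. By Proposition \ref{P:persist}, so does $(\psi^n)^{[0]}$. This contradicts \eqref{lindisp} and (ii). Negative times are treated in the same way, and Proposition \ref{P:control} gives scattering.

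Finally, suppose that $\sup_k\|P_k\nabla\vp^n_0\|_{L^2}$ or $\|e^{it\Delta}\nabla\vp^n_0\|_4$ tends to $0$. Then all profiles of $e^{it\Delta}\nabla\vp_0^n$ vanish, so \eqref{lindisp} holds for large $n$. By (i) and (ii), all profiles of $e^{it\Delta}\Psi_0^n$ vanish too. Since $1_B1_{B'}(-i\nabla)$ is compact, $\mathcal W_\eps(\vp_0^n)\to0$ for fixed $\eps$.\qed

\section{The interaction Morawetz inequality}\label{S:mor}

Here we prove Proposition \ref{P:mor}. By scaling we take $k=0$. Norms in this section are taken in $x$.

\subsection{The truncated equation}\label{SS:trunc}

This subsection does not use $E<\pi$. Write
\[
P=P_{\le0},\quad\ell=P\psi,\quad h=\psi-\ell,\quad\tA=PA,\quad\tV=PV,\quad\mu=\mu_0,\quad y=y_0 .
\]
Then $|\ell|^2+|\nabla\ell|^2+|\nabla\tA|\ls\mu\ls1$ and $\mu(x+z)\ls\jb z^{10}\mu(x)$. With $\delta_zg=g(\cdot-z)-g$, the definition of $y$ gives
\begin{equation}\label{diff}
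\|\delta_z\psi\|_4^2+\|\mu^{1/2}\delta_z\psi\|_2\ls\jb z^6y .
\end{equation}
Let $[g]=\|g-Pg\|_2+\|\nabla Pg\|_2\sim\sup_z\jb z^{-6}\|\delta_zg\|_2$. Since $|\psi|\ls\mu^{1/2}+|h|$, \eqref{diff} implies $[\psi\otimes\bar\psi]\ls y$, and hence $[\nabla A]\ls y$. Interpolating with $\|A\|_2\ls1$ gives
\[
\|A-\tA\|_{H^1}+\|A-\tA\|_4^2+\|\tA\|_\infty^2+\|\nabla\tA\|_2^2\ls y,
\]
so $[|A|^2]\ls y$ too. Apply Nash's inequality $\|g\|_2^2\ls\|g\|_1\|\nabla g\|_2$ and Bernstein's inequality to $P(\psi\otimes\bar\psi)$ and $P|A|^2$. We conclude that
\begin{equation}\label{zeta}
[V]+[\nabla A]\ls y,\qquad\zeta:=\|\tV\|_2+\|\tA\|_\infty\ls\min(1,y^{1/2}).
\end{equation}

Let $\kappa$ be the kernel of $P$. We use the identity of Constantin, E, and Titi \cite{CET},
\[
\mathcal C(a,b):=P(ab)-Pa\,Pb=\int\kappa(z)\,\delta_za\,\delta_zb\,dz-(a-Pa)(b-Pb).
\]
Applying $P$ to $\cL\psi=V\psi$ gives
\begin{equation}\label{elleq}
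(i\partial_t+\Delta+2i\tA\cdot\nabla-\tV)\ell=\cR:=\cR^1+\dv\cR^2,
\end{equation}
where $\cR^1=\mathcal C(V,\psi)-2i\dv\mathcal C(A-\tA,\psi)$ and $\cR^2=-2i\,\mathcal C(\tA,\psi)$. Every $\mathcal C(a,b)$ has bounded spectrum, and $|\delta_z\tA|\ls\jb z^{11}\mu$. So the bounds above give
\begin{gather}
\|\cR^1\|_1\ls y,\qquad\|\mu^{1/2}\cR^1\|_1\ls y^2,\qquad\|\mu^{-1/2}\cR^2\|_2+\|\mu^{-1/2}\nabla\cR^2\|_2\ls y,\label{Rb}\\
\|\mathcal C(\psi,\bar\psi)\|_2+\|\mathcal C(A,A)\|_2+\|\mathcal C(A,\psi)\|_2\ls y .\label{Cb}
\end{gather}

\subsection{The force}

For the rest of this section, $D_\alpha=\partial_\alpha+i\tA_\alpha$, where $\tA_t:=PA_t+P|A|^2-|\tA|^2$. Let $u=(\ell_+,\ell_-)$. Then \eqref{elleq} becomes
\[
iD_tu_\pm+D_lD_lu_\pm\pm(Pq)u_\pm=\cR_\pm .
\]
Define $\rho_\pm=|u_\pm|^2$, $j^\pm=\Im(\bar u_\pm Du_\pm)$, and
\[
\rho=\rho_++\rho_-,\qquad b=\rho_+-\rho_-,\qquad j=j^++j^-,\qquad H=u_+\bar u_- .
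\]
Note that $\int\rho\le E$. With $F_{\alpha\beta}=\partial_\alpha\tA_\beta-\partial_\beta\tA_\alpha$, the balance laws are
\begin{align*}
\partial_t\rho&=-2\dv j+2\Im(\bar u\cdot\cR),\\
\partial_tj_m&=-2\partial_l\Re(\overline{D_mu}\cdot D_lu)+\tfrac12\partial_m\Delta\rho+\Phi_m+2\Re(\bar\cR\cdot D_mu)-\partial_m\Re(\bar u\cdot\cR),\\
\Phi_m&=\rho F_{tm}+2F_{lm}j_l+b\,\partial_mPq .
\end{align*}

Let $\Xi$ denote any function with $\|\Xi\|_2\ls y$. Identify vectors with complex numbers, so that $\nabla=\partial_1+i\partial_2$, and put $\partial=\partial_1-i\partial_2$. By \eqref{curl}, \eqref{sys}, and \eqref{Cb},
\begin{gather*}
F_{12}=Pq=b+\Xi,\qquad F_{t1}+iF_{t2}=2\partial H+\partial_1\Xi+\partial_2\Xi,\\
\tau:=(D_1-iD_2)u_+=(D_1+iD_2)u_-+\Xi .
\end{gather*}
Up to $O(|u||\Xi|)$, the last relation gives
\[
\partial H=\tau\bar u_-+u_+\bar\tau=\big(\tfrac12\nabla\rho_-+ij^-\big)+\big(\tfrac12\nabla\rho_+-ij^+\big).
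\]
Apart from errors, $\Phi=2\rho\,\partial H+2ibj+b\nabla b$. Moreover
\[
\rho(j^+-j^-)-bj=2(\rho_-j^+-\rho_+j^-)=2\big(\Im(\bar H\partial_1H),\Im(\bar H\partial_2H)\big).
\]
With $\nabla^\perp=(-\partial_2,\partial_1)$, we arrive at
\begin{equation}\label{force}
\Phi=\tfrac12\nabla(\rho^2+b^2)-4\Im(\bar H\nabla^\perp H)+\Phi^{\rm err}.
\end{equation}
The error is a sum of terms $\rho\,\partial_l\Xi$, $b\,\partial_l\Xi$, and $O(|\Xi|(|j|+|u|^3))$.

For a unit vector $\theta$, let
\[
M_\theta=\iint\operatorname{sgn}(\theta\cdot(x-x'))\;\theta\cdot j(x)\,\rho(x')\,dx\,dx',
\]
and let $M$ be the average of $M_\theta$ over $\theta$. Then $M=\int\mathbf a\cdot j$, where $\mathbf a=\frac2\pi\frac x{|x|}*\rho$. Also
\begin{equation}\label{Mb}
|M|\ls\|j\|_1\ls\|\nabla\ell\|_2+\|\tA\|_2\|\ell\|_4^2\ls\|\nabla\ell\|_2 .
\end{equation}

\subsection{The error terms}

We show that $\cR$ and $\Phi^{\rm err}$ contribute $O(y^2)$ to $dM/dt$. Let $\mathbf b(x)=\frac2\pi\int\frac{x-x'}{|x-x'|}\cdot j(x')\,dx'$. The functions $\mathbf a$, $\nabla\mathbf a$, and $\mathbf b$ are bounded.

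Both $\rho$ and $Pq$ are bounded in $L^1$ and have gradient $O(y)$ in $L^2$. So their $L^p$ norms are $O(y^{1-1/p})$ for $p=\frac32,3$. Also $\|j\|_{3/2}\ls\|\ell\|_3^2\ls y^{1/3}$. The Hardy--Littlewood--Sobolev and Calder\'on--Zygmund inequalities then give
\begin{gather*}
\|u\|_6+\|\mu^{1/2}\|_6+\|\tA\|_6+\|\nabla\mathbf a\|_6+\|\nabla\mathbf b\|_6\ls y^{1/3},\\
\|j\|_2+\|\nabla(\mathbf a\rho)\|_2+\|\nabla(\mathbf ab)\|_2\ls y .
\end{gather*}
Hence $\int\mathbf a\cdot\Phi^{\rm err}=O(y^2)$, after an integration by parts. Likewise the terms with $\cR$ in the two balance laws contribute at most a constant times
\[
\int\mu^{1/2}|\cR^1|+\int\big(|\cR^2|+|\nabla\cR^2|\big)\Big(|\nabla u|+\big(|\tA|+|\nabla\mathbf a|+|\nabla\mathbf b|\big)|u|\Big).
\]
This is $O(y^2)$ by \eqref{Rb}.

\subsection{The main terms}

Choose oriented coordinates with $\theta=(1,0)$, and write $g^\flat(x_1)=\int g\,dx_2$. Dropping the errors, we have $\partial_t\rho^\flat=-2\partial_1j_1^\flat$ and
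\[
\partial_tj_1^\flat=\partial_1\Big(-2|D_1u|^2+\tfrac12\partial_1^2\rho+\tfrac12(\rho^2+b^2)\Big)^\flat+4\big(\Im\bar H\partial_2H\big)^\flat .
\]
The main part of $dM_\theta/dt$ is therefore
\begin{equation}\label{Mtheta}
\begin{split}
\int\Big[4\rho^\flat(|D_1u|^2)^\flat-4(j_1^\flat)^2&+(\partial_1\rho^\flat)^2-\rho^\flat(\rho^2+b^2)^\flat\\
&+4(\operatorname{sgn}*\rho^\flat)(\Im\bar H\partial_2H)^\flat\Big]dx_1 .
\end{split}
\end{equation}

Fix $x_1$ with $\rho^\flat>0$, and let $\upsilon=j_1^\flat/\rho^\flat$. The first two terms add up to $4\rho^\flat(|(D_1-i\upsilon)u|^2)^\flat$. For a Hermitian matrix $\sigma$ of norm one,
\[
\partial_1(\bar u\cdot\sigma u)=2\Re\big(\overline{\sigma u}\cdot(D_1-i\upsilon)u\big).
\]
By Cauchy--Schwarz, those two terms are thus at least $(\partial_1(\bar u\cdot\sigma u)^\flat)^2$. Optimizing over unit linear combinations of the Pauli matrices gives
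\[
4\rho^\flat(|D_1u|^2)^\flat-4(j_1^\flat)^2\ge(\partial_1b^\flat)^2+4|\partial_1H^\flat|^2 .
\]
In the last term of \eqref{Mtheta}, the factor $\operatorname{sgn}*\rho^\flat$ is bounded by $E$ and does not depend on $x_2$. By Plancherel in $x_2$, that term is at most $4E\||\partial_2|^{1/2}H\|_2^2$ in absolute value.

Now average over $\theta$, and write $\|g\|=\||\nabla|^{1/2}g\|_2$. By the Fourier slice theorem, $\int|\partial_1g^\flat|^2dx_1$ averages to $2\|g\|^2$. The averages of $|\theta\cdot\xi|$ and $\delta(\theta\cdot z)$ are $\frac2\pi|\xi|$ and $(\pi|z|)^{-1}$. Hence
\begin{equation}\label{Mdot}
\begin{split}
\frac{dM}{dt}\ge{}&2\|\rho\|^2+2\|b\|^2+8\Big(1-\frac E\pi\Big)\|H\|^2\\
&-\frac1\pi\iint\frac{(\rho^2+b^2)(x)\,\rho(x')}{|x-x'|}\,dx\,dx'-Cy^2 .
\end{split}
\end{equation}

\begin{lem}
If $\rho,b$ are real and $\|\rho\|_1,\|b\|_1\le E$, then the double integral in \eqref{Mdot} is at most $2E(\|\rho\|^2+\|b\|^2)$.
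\end{lem}

\begin{proof}
For $g\in\{\rho,b\}$ define $r_g$ by $\|g\|^2=E^2r_g^3/(6\pi)$. Among functions with $|\hat g|\le E$ and this value of $\|g\|$, the $L^2$ and $\dot H^{-1/2}$ norms are largest when $\hat g=E1_{|\xi|\le r_g}$. So
\[
\|g\|_2^2\le\frac{E^2r_g^2}{4\pi},\qquad\||\nabla|^{-1}g\|^2\le\frac{E^2r_g}{2\pi}.
\]
The sharp Sobolev inequality \cite[Theorem 8.4]{LL} is $\|g\|_4^2\le\pi^{-1/2}\|g\|^2$. Since $|x|^{-1}*\rho=2\pi|\nabla|^{-1}\rho$, we get
\[
\iint\frac{g(x)^2\rho(x')}{|x-x'|}\le2\pi\|g\|_2\|g\|_4\||\nabla|^{-1}\rho\|_4\le\sqrt3\,E\,\|g\|^{5/3}\|\rho\|^{1/3}.
\]
Finally, $s^{5/3}\le s^2+\frac1{14}$ for $s\ge0$, and $\frac{15}{14}\sqrt3<2$.
\end{proof}

Thus $dM/dt\ge2(1-E/\pi)\|\rho\|^2-Cy^2$. Since $\|\ell\|_8^4\ls\|\rho\|^2$, integrating and using \eqref{Mb} proves Proposition \ref{P:mor}.\qed

\section{Long-time estimates}

Here we prove Proposition \ref{P:long}. We take $k=0$ and keep the notation of \S\ref{SS:trunc}. Let $Y=\cY_0(J)^{1/2}$ and
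\[
\bW:=\sum_{j<0}W_2^{(j)}+\jb x^{-2}*|\ell|^2 .
\]

\subsection{The low-frequency weight}

The point of the next lemma is that it needs no bound on $\|\ell\|_{L^4(J)}$.

\begin{lem}\label{L:tame}
If $Y\le1$, then $\bW$ is $0$-tame on $J$ with bound $1$.
\end{lem}

\begin{proof}
Norms in this proof are taken in $x$. Fix $\theta$ and a point $x_0$. Put $r=\theta\cdot(x_0-x)$, $\Theta_j=\arctan(2^jr)$, and $\Lambda_j=P_j^{1/2}$. Define
\[
a(t,x_0)=\sum_{j\le1}\int\Theta_j\big(|\Lambda_j\ell|^2+2^{j/8}|\ell|^2\big)dx,\qquad w_j=\int2^j\jb{2^jr}^{-2}|\ell|^2dx .
\]
Then $a$ is bounded and $\nabla a=w\theta$, where $w$ varies slowly at unit scale, $\bW\ls w$, and $\sum_{j\le1}2^{j/8}w_j\le w$. We must show that $|\partial_ta|\ls w+y^2$.

The linear flux contributes $O(w)$, by the weighted Bernstein inequality. Let
\[
\mathcal F=(i\partial_t+\Delta)\ell=\tV\ell-2i\dv(\tA\ell)+\cR^1+\dv\cR^2 .
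\]
Since $\tV$ is Hermitian, integration by parts and \eqref{Rb} give $|\Im(\mathcal F,\Theta_j\ell)_{L^2}|\ls w_j+y^2$. This handles the terms with $2^{j/8}$.

For the others, write $\sum_{j\le1}\Lambda_j(\Theta_j\Lambda_j\ell)=\Theta_0\ell+o$. The term $\Theta_0\ell$ was just treated. If $\kappa^j$ is the kernel of $\Lambda_j$, then
\[
o(x)=\sum_{j\le1}\int\kappa^j(x-z)\big(\Theta_j(z)-\Theta_0(x)\big)\Lambda_j\ell(z)\,dz .
\]
The difference in parentheses is $O(\jb{2^jr}^{-1}\jb{2^j(x-z)})$. With $m_j=\jb{2^jr}^{-1}K_{2^{-j}}*|\ell|$, we get $|o|\ls\sum m_j$ and $|\nabla o|\ls|\ell\,\nabla\Theta_0|+\sum2^jm_j$. By Cauchy--Schwarz,
\begin{gather*}
\|m_j\|_\infty+2^j\|m_j\|_2\ls2^{j/2}w_j^{1/2},\\
\|m_j\ell\|_2+2^j\|m_j\ell\|_1\ls2^j\int\jb{2^jr}^{-1}|\ell|^2dx\ls\sum_{i\le j}w_i .
\end{gather*}
In particular $\|o\|_\infty+\|\nabla o\|_2\ls w^{1/2}$. Using \eqref{zeta} and \eqref{Rb}, we find
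\[
|(\mathcal F,o)_{L^2}|\ls yw^{1/2}+\zeta\sum_{i\le1}\jb i\,w_i .
\]
Indices with $\zeta\le2^{i/4}$ contribute $O(w)$ to the last term. For the others we use $w_i\ls2^i\le\zeta^4$; they contribute $O(\zeta^4)=O(y^2)$.
\end{proof}

We return to spacetime norms on $J$, and let $\Xi$ denote any nonnegative function with $\|\Xi\|_2\ls Y$. Then
\begin{equation}\label{dom}
|A|+|\nabla A|+|V|+|\tV|+\mu\ls\bW+\Xi .
\end{equation}
For $A$ this follows from \eqref{Aj}, since $\|P_j\psi\|_4^2\ls Y$ for $j\ge0$. The functions $\nabla A$, $A_t$, and $q$ are zero-order multipliers applied to $\psi\otimes\bar\psi=\ell\otimes\bar\ell+O(\Xi)$. On functions with bounded spectrum, these multipliers have kernels $O(\jb x^{-2})$. Also $|A|^2\ls|\tA|+\Xi\ls|A|+\Xi$. The bounds for $\tV$ and $\mu$ follow by convolution.

\subsection{High frequencies}

Assume that $Y$ and $\eta:=\|h(t_0)\|_{L^2_x}$ are small. For $k\ge k_0$ set
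\[
\bW_k=\bW+\sum_{0\le j\le k-k_0}W_{3/2}^{(j)},\qquad z_k^2=\|P_k\psi\|_4^2+2^k\iint\bW_k|P_k\psi|^2,\qquad Z^2=\sum_{k\ge k_0}z_k^2 .
\]
The weight $\bW_k$ is $(k-k_0)$-tame with bound $1+\sum_{j\ge0}d_j(\psi)$. Hence $Z$ is finite. It depends continuously on $J$ and vanishes for $J=\{t_0\}$. We may therefore assume $Z\le1$, provided we improve this bound.

We claim that for $k\ge0$
\begin{equation}\label{higheq}
\begin{gathered}
\cL_k\Pi_k\psi=\tV\Pi_k\psi+F_k+\mu^{1/2}F_k',\\
\|F_k\|_{\ell^2L^{4/3}}\ls Y^{3/2}+YZ,\qquad\|F_k'\|_{\ell^2L^2}\ls Y .
\end{gathered}
\end{equation}
In $F_k$ we place the terms
\[
[\Pi_k,\tV]h,\qquad\Pi_k((V-\tV)h),\qquad[\Pi_k,(A-\tA)\cdot\nabla]\psi,\qquad P_{>k-k_0}A\cdot\nabla\Pi_k\psi .
\]
They are bounded using \eqref{zeta} and $\|h\|_4+\|\nabla\ell\|_4\ls Y^{1/2}$. For the part of the third term involving $h$ we use \eqref{comm} and $\|P_kh\|_{\ell^2L^4}\ls Y^{1/2}+Z$.

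In $\mu^{1/2}F'_k$ we place the remaining terms,
\[
[\Pi_k,\tV]\ell,\qquad\Pi_k((V-\tV)\ell),\qquad[\Pi_k,\tA\cdot\nabla]\psi .
\]
For the first two, use $|\ell|\ls\mu^{1/2}$ and $[V]\ls y$. Since $|\nabla\tA|\ls\mu$, the third is bounded by $\mu$ times an average of $|P_{[k-3,k+3]}h|$ if $k\ge10$, and of $|h|+|\nabla\ell|$ otherwise. Square summability follows from $\sum_{k\ge0}\|\mu^{\pm1/2}\Pi_kg\|_2^2\ls\|\mu^{\pm1/2}g\|_2^2$. This holds because $|\nabla\mu|\ls\mu$, so that commuting $\Pi_k$ with the weight gains $2^{-k}$. This proves \eqref{higheq}.

The term $\tV\Pi_k\psi$ does not contribute to $d_k(\psi)$. Hence \eqref{higheq} gives $\sum_{k\ge0}d_k(\psi)\ls1$, and $\bW_k$ is tame with bound $1$. For $k\ge k_0$, \eqref{dom} gives
\begin{equation}\label{mupsi}
\|\mu^{1/2}\Pi_k\psi\|_2\ls(2^{-k/2}+Y^{1/2})z_k .
\end{equation}
Let $\eta_k=\|P_k\psi(t_0)\|_{L^2_x}$. Let $\alpha_k$ be the sum of $\|F_k\|_{4/3}+(2^{-k/2}+Y^{1/2})\|F_k'\|_2$ over the choices of $\Pi_k$. The first part of Lemma \ref{L:kato} gives
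\[
2^k\iint\bW_k|P_k\psi|^2\ls\eta_k^2+z_k\alpha_k .
\]
By \eqref{Aj} and \eqref{zeta}, $|P_{\le k-k_0}A|\ls\bW_k+2^{-k}\Xi$. So \eqref{dom}, \eqref{higheq}, Strichartz, and the second part of Lemma \ref{L:kato} give
\[
\|P_k\psi\|_4\ls\eta_k+\alpha_k+Yz_k+\Big(2^k\iint\bW_k|P_k\psi|^2\Big)^{1/2}.
\]
Together these imply $z_k\ls\eta_k+\alpha_k$. Thus $Z\ls\eta+Y$, which closes the continuity argument, and
\begin{equation}\label{zk}
z_k\ls2^{-k/2}Y+\eta+Y^{3/2}.
\end{equation}

\subsection{The recursion}

Let $m\ge k_0$ and $g=|P_{>m}\psi|+2^{-m}|\nabla P_{\le m}\psi|$. Uniformly in $m$, we have $\mu_m\ls\mu+\Xi$, $\|P_{>m}\psi\|_4\ls Z$, and $\|g\|_4\ls2^{-m}Y^{1/2}+Z$. By \eqref{mupsi} and \eqref{zk},
\[
\|\mu^{1/2}g\|_2\ls2^{-m}Y+\sum_{k\ge k_0}\min(1,2^{k-m})2^{-k/2}z_k+Y^{1/2}Z\ls m2^{-m}Y+\eta+Y^{3/2}.
\]
Therefore
\[
\cY_m(J)\le C\big(m^24^{-m}+Y\big)\cY_0(J)+C\eta^2 .
\]
Choose $m$, and then $\delta>0$, so that the first coefficient is at most $\frac12 2^{-3m/2}$ when $\cY_0(J)\le\delta$. Since $t_0\in J$ is arbitrary, this proves the proposition for such $J$. Any other $J$ can be cut into intervals with $\delta/2\le\cY_0\le\delta$. We take $C\eta_0^2\le\frac14 2^{-3m/2}\delta$ and sum over these intervals.\qed

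\section{Profiles and the dispersed limit}\label{S:prof}

In this section we often omit the index $n$. Constants may depend on the $L^4$ bound $L$, except where noted.

\subsection{Proof of Proposition \ref{P:persist}}

Fix a sign and write $u=\psi_\pm$. Then $\cL u=Vu$, where $V$ now denotes the corresponding real scalar. We may assume that $I_n=[\tau_n,\tau_n']$, that $\lambda_n=1$, and that $g_n$ involves no translation. Let $k=0$ in the unboosted case, and $2^k\le|\xi_n|<2^{k+1}$ in the boosted case.

Fix $K\ge3$. Put $P=P_{[k-K,k+K]}$, $\phi=Pu$, and $B=A'_{k-K}$. Then
\[
(i\partial_t+\Delta+2iB\cdot\nabla)\phi=F:=P(Vu)-2i[P,A\cdot\nabla]u-2iA''_{k-K}\cdot\nabla\phi .
\]
By Proposition \ref{P:control}, $\|F\|_4^{\phantom{1}}$-type bounds are not needed; what we use is that $\|F\|_{4/3}$ and $2^k\iint W_{k-K}|\phi|^2$ are bounded, with constants depending on $K$.

For dyadic $R\ge1$, let $\Omega_R(t)$ be the Weyl quantization of the symbol
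\[
(x,\eta)\mapsto\exp\big(-R^{-2}(|x-2t\eta|^2+|\eta-\xi_n|^2)\big).
\]
It is self-adjoint and commutes with $i\partial_t+\Delta$. Let $\sigma=\jb{2t}/R$. A Gaussian integration shows that the kernels of $\Omega_R$ and $R[\Omega_R,\nabla]$ are $O(K_\sigma(x-x'))$. The operator $\Omega^0_R=g_n^{-1}\Omega_Rg_n$ does not depend on $n$. At each time it is compact, and it tends strongly to the identity as $R\to\infty$.

Since $B\cdot\nabla$ is skew-adjoint,
\begin{equation}\label{Omega}
\begin{split}
\frac d{dt}(\phi,\Omega_R\phi)_{L^2_x}={}&2\Im(F,\Omega_R\phi)_{L^2_x}\\
&-2\big([\Omega_R,B]\cdot\nabla\phi+B\cdot[\Omega_R,\nabla]\phi,\phi\big)_{L^2_x}.
\end{split}
\end{equation}
We have $\sum_RK_\sigma(z)\ls|z|^{-2}$ and $K_\sigma*W_2^{(j)}\ls W^{(j)}_{3/2}$. So by \eqref{Aj} and \eqref{Adiff}, the absolute values of the last term, summed over $R$, are $O(2^k\int W_{k-K}|\phi|^2dx)$. The time integrals of this term are therefore bounded in $\ell^1_R$, uniformly in $n$. Their limits as $n\to\infty$ must tend to $0$ as $R\to\infty$.

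Let $\chi,\chi'$ be the two profiles. Let $U$ and $F_\infty$ be the weak limits of $g_n^{-1}(1_{I_n}u)$ and $g_n^{-1}(1_{I_n}F)$. The first convergence is strong in $L^2_{\rm loc}$, by \eqref{step}. The multipliers $g_n^{-1}Pg_n$ converge strongly to $P_\infty$, which is $P$ in the unboosted case and the identity otherwise.

The operator $\Omega_R^0(t):L^2\to L^4$ is compact, with norm $O_R(\jb t^{-1/2})$. By dominated convergence, $\Omega_R^0g_n^{-1}(1_{I_n}\phi)\to\Omega^0_RP_\infty U$ in $L^4$. Integrate \eqref{Omega}, let $n\to\infty$, and then let $R\to\infty$. We obtain
\begin{equation}\label{massdiff}
\|P_\infty\chi'\|_{L^2_x}^2-\|P_\infty\chi\|_{L^2_x}^2=2\Im\iint F_\infty\overline{P_\infty U}.
\end{equation}

In the coordinates moving with $g_n$, let $V_\infty$ and $B_\infty$ be the weak $L^2$ limits of $V$ and $2^kA''_{k-K}$. Both are real, and $\dv B_\infty=0$.

In the boosted case, the commutator in $F$ tends to $0$ by \eqref{comm}. Thus $F_\infty=(V_\infty+2B_\infty\cdot\lim2^{-k}\xi_n)U$, and the right side of \eqref{massdiff} vanishes.

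In the unboosted case, let $A_\infty$ be the weak limit of $A$. Then
\[
F_\infty=P(V_\infty U)-2i[P,A_\infty\cdot\nabla]U-2iB_\infty\cdot\nabla PU .
\]
The last term contributes nothing to \eqref{massdiff}. The contribution of the others tends to $0$ as $K\to\infty$, because $V_\infty$ is real and by \eqref{DL}.\qed

\subsection{Wave packets}

We turn to Proposition \ref{P:nls}. It suffices to prove it along a subsequence of any given subsequence.

\begin{lem}\label{L:packets}
For each $\eta>0$, along a subsequence,
\[
\Big\|1_{I_n}\psi^n-\sum_\alpha\omega^\alpha u^\alpha\Big\|_4\le\eta,\qquad u^\alpha=g_n^\alpha U^\alpha .
\]
The sum is finite. The $g_n^\alpha$ are boosted and pairwise orthogonal, $(\lambda^\alpha_n)^2\ls_\alpha|I_n|$, and $\xi_n^\alpha/|\xi_n^\alpha|\to\omega^\alpha$. The $U^\alpha$ are scalar Schwartz functions with compact spatial spectrum.
\end{lem}

\begin{proof}
Apply the theorem of Merle and Vega to each free wave in \eqref{step}. Let the rescaled time cutoffs converge, and merge equivalent sequences. This gives $1_{I_n}\psi=\sum g_n^\alpha\Phi^\alpha+r^n$, with $\Phi^\alpha\in L^4$, orthogonal $g_n^\alpha$, and $\|r^n\|_4\le\eta/4$.

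Let $r^\alpha$ be the weak limit of $(g_n^\alpha)^{-1}r^n$. Testing $r^n$ against $\sum|g_n^\alpha r^\alpha|^2g_n^\alpha r^\alpha$ gives $\sum\|r^\alpha\|_4^4\le(\eta/4)^4$. At the cost of another $\eta/4+o(1)$, we may thus assume that $\Phi^\alpha$ is the weak limit of $(g_n^\alpha)^{-1}(1_{I_n}\psi)$.

If $\Phi^\alpha\ne0$, then $(\lambda_n^\alpha)^2\ls_\alpha|I_n|$, and dispersion forces $g_n^\alpha$ to be boosted. Rescale to $\lambda_n^\alpha=1$. By \eqref{curl}, $\curl\psi$ is bounded in $L^\infty_tL^1_x$. Apply $(g_n^\alpha)^{-1}$, divide by $|\xi_n^\alpha|$, and pass to the limit. This shows that $\Phi^\alpha$ is a scalar multiple of $\omega^\alpha$. It remains to approximate the scalar in $L^4$.
\end{proof}

By orthogonality, up to errors $O(\eta)+o(1)$ in $L^2$,
\begin{equation}\label{Vpack}
q=0,\qquad A_t=\sum_\alpha b^\alpha,\qquad b^\alpha:=\big(\tfrac12-\Delta^{-1}(\omega^\alpha\cdot\nabla)^2\big)|u^\alpha|^2 .
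\end{equation}
Hence $\|\nabla A\|_2\to0$, then $\|A\|_4\to0$, and $V=A_t+o(1)$ in $L^2$.

\subsection{A bound independent of $L$}

We claim that $\|[\Pi_k,V]\psi\|_{\ell^2L^{4/3}}\to0$. For any $b$ we have $\|[\Pi_k,b]\psi\|_{\ell^2L^{4/3}}\ls\|b\|_2\|\psi\|_S$. So by \eqref{Vpack} it suffices to treat a single $b=b^\alpha$. Rescale to $\lambda_n^\alpha=1$. Then $b$ has bounded spectrum and is bounded in $L^2\cap L^{4/3}$, and $|I_n|\gtrsim_\alpha1$.

For $k>K$, the commutator is $O(2^{-k}\|\nabla b\|_2)$ in $L^{4/3}$. For large $K$, the indices $k\le K$ contribute at most $C\|b\|_{4/3}\sum_{k\le K+5}\|P_k\psi\|_\infty$. This tends to $0$ by dispersion and the bound $\|P_k\psi\|_\infty\ls2^k$. The claim follows.

Since $V$ is Hermitian, the claim and \eqref{comm} give $\sum_k\|\Im(\overline{\Pi_k\psi}\cdot\cL_k\Pi_k\psi)\|_1\to0$. Therefore $\limsup\cM\le C$, and so $\limsup\cB_{I_n}\le C$, with $C$ independent of $L$.

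\subsection{The cubic equation}

Fix a large $M$ and let $\Sigma_k=[2^{-k}/M,2^{-k}M]$. Lemma \ref{L:A}, applied to the complement of $\Sigma_k$, gives
\[
A=\PP\int_{\Sigma_k}\Gamma_s\,ds+B_k+B_k',\qquad|B_k|\ls W_k,\qquad2^k\|B_k'\|_2\le\epsilon(M)L^2 .
\]
Here $\epsilon(M)\to0$ as $M\to\infty$, and the bound on $B_k$ does not depend on $L$ or $M$. By \eqref{comm}, we may replace $A\cdot\nabla\psi$ in Duhamel's formula by $\sum_k\tP_k(A\cdot\nabla P_k\psi)$, with an error $o(1)$ in $S$. By Lemma \ref{L:kato}, the $B_k$ then contribute at most $C(\cM\cB_{I_n})^{1/2}$, with $C$ independent of $L$ and $M$. The $B_k'$ contribute $O(\epsilon(M))$.

Next we replace $\Gamma_s$ by $\Gamma^0_s(\psi,\psi)$, where
\[
\Gamma_s^0(g,g'):=\Im\big(\overline{2sG_s\dv g}\;G_sg'\big).
\]
Let $o_s(t,x)$ be the $L^2$ mean oscillation of $(\vp,e)$ with respect to the weight $K_s(x-\cdot)$. For a real Schwartz kernel $\kappa$, \eqref{frame} gives
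\[
\kappa_s*\nabla\vp=\Re\big(\overline{G_se}\;\kappa_s*\psi\big)+O\big(o_s(K_s*|\psi|^2)^{1/2}\big).
\]
Both $|G_s\vp|$ and $\det(G_s\vp,G_sv,G_sw)$ equal $1+O(o_s)$. Hence $|\Gamma_s-\Gamma_s^0(\psi,\psi)|\ls o_s\,K_s*|\psi|^2$.

For any fixed $C'$, dispersion and Lemma \ref{L:fixed} show that $o_s\to0$ uniformly on $s^2\le C'|I_n|$. For larger $s$ we use $o_s\ls1$ and $\|P_k\psi\|_4\ls(2^{2k}|I_n|)^{1/4}$. So the replacement costs $o(1)$.

What remains of $A\cdot\nabla\psi$ is $\mathcal T(\psi,\psi,\psi)$, where
\[
\mathcal T(g,g',g''):=\sum_k\tP_k\Big(\PP\int_{\Sigma_k}\Gamma_s^0(g,g')\,ds\cdot\nabla P_kg''\Big).
\]
For fixed $M$, this operator is bounded from $(L^4)^3$ to $L^{4/3}$. Indeed, a square function estimate for $g$ and a maximal function estimate for $g'$ give
\[
\sum_k2^{2k}\Big\|\int_{\Sigma_k}\Gamma^0_s(g,g')\,ds\Big\|_2^2\ls_M\|g\|_4^2\|g'\|_4^2 .
\]
We then pair with an $L^4$ function, and use its square function and the maximal function of $g''$.

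We may therefore insert Lemma \ref{L:packets}, at the cost $O_M(\eta)$. The spectrum of $u^\alpha$ lies in a disc of radius $o(|\xi_n^\alpha|)$ about $\xi_n^\alpha$. So $G_s$, $sG_s\nabla$, and the dyadic multipliers act on $u^\alpha$ as their symbols at $\xi_n^\alpha$, up to $o(1)$ in $L^4$. Only boundedly many $k$ occur for each packet in the third argument. By orthogonality, terms involving different packets tend to $0$.

For a single packet $\omega u$, and $2^k\sim|\xi|$,
\begin{align*}
\int_{\Sigma_k}\Gamma_s^0(\omega u,\omega u)\,ds&=-\omega|u|^2\int_{\Sigma_k}2s|\xi|e^{-2s^2|\xi|^2}ds+o(|\xi|^{-1})\\
&=-\frac{1+O(M^{-2})}{2|\xi|}\,\omega|u|^2+o(|\xi|^{-1})
\end{align*}
in $L^2$. Consequently, in $L^{4/3}$,
\[
-2i\mathcal T(\omega u,\omega u,\omega u)=-\big(1+O(M^{-2})\big)\Big[\big(1-\Delta^{-1}(\omega\cdot\nabla)^2\big)|u|^2\Big]\omega u+o(1).
\]
The nonlocal term cancels the one in \eqref{Vpack}. Summing over packets and using orthogonality once more,
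\[
V\psi-2i\mathcal T(\psi,\psi,\psi)=-\tfrac12|\psi|^2\psi+O(M^{-2})+O_M(\eta)+o(1)\quad\text{in }L^{4/3}.
\]
Finally, $\frac12|\psi|^2=|f|^2+o(1)$ in $L^2$. Let $n\to\infty$, then $\eta\to0$, then $M\to\infty$. This proves Proposition \ref{P:nls}.\qed

\end{document}
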